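\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newcommand{\ui}{\mathrm{i}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\vl}{\boldsymbol{l}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\begin{center}
{\LARGE\bf Delocalisation and quantum diffusion on\\[3mm]
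quantum graphs of small resistance}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider Laplacians on metric graphs with rationally independent edge
lengths and vertex conditions that spread an incoming wave over the outgoing
edges. We prove that eigenfunctions are delocalised once all effective
resistances of the graph are below a negative power of the logarithm of its
number of edges. Neither a spectral gap nor a tree-like structure is needed.
Up to logarithmic factors, almost all eigenfunctions then obey the optimal
sup-norm bound, and quantum transport is classical until the Heisenberg time.
We also obtain quantum ergodicity and a sub-Poissonian number variance. For
lattices of size $L$ in any dimension $d\geq2$, a vertex degree polylogarithmic
in $L$ suffices. On infinite lattices whose degree grows polylogarithmically,
the quantum evolution with random phases has absolutely continuous spectrum.
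\end{abstract}

\section{Introduction}

Quantum graphs entered quantum chaos through the work of Kottos and Smilansky
\cite{KS}. Their trace formula is exact, as is its extension to general self
adjoint vertex conditions by Bolte and Endres \cite{BE}. This suggested that on
graphs one might be able to prove how classical motion governs a quantum
system; see \cite{BG} for a recent survey.

For eigenfunctions, proofs exist at two extremes. Anderson localisation is
known for disordered lattices of edges in suitable regimes \cite{EHS,KP}.
Delocalisation is known on trees \cite{ASW}, and quantum ergodicity for graphs
derived from interval maps \cite{BKS} and for tree-like expanders
\cite{BW,ISW}. Recent results on spectral statistics \cite{HHW,MO} concern
ensembles of random graphs. A broader criterion for quantum ergodicity was
derived by non-rigorous supersymmetric methods in \cite{GKP}.

Between these extremes lie graphs with diffusive classical motion, such as
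lattices. According to Thouless \cite{Th} and the scaling theory of
localisation \cite{AALR}, their fate is decided by the classical conductance:
states should be extended whenever it is large. In two dimensions this predicts
an exponentially large localisation length. The closest rigorous results we
know of concern random band matrices of size $L$ and band width $W$. These
are delocalised for $W\geq L^{1/2+\varepsilon}$ in one dimension \cite{YY,ER}
and for $W\geq L^{\varepsilon}$ in higher dimensions \cite{DYYY2,DYYY3}.
Absolutely continuous spectrum is also known on antitrees, whose width grows
polynomially \cite{Sa}.

Our goal is to prove the criterion of Thouless for quantum graphs of arbitrary
geometry, up to a power of a logarithm. Let the graph have $E$ edges, and let
$\cR$ be the largest effective resistance between two vertices when each edge
is a unit resistor. For the vertex conditions of Definition~\ref{mixing} we
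show that the single condition
\begin{equation}\label{criterion}
 \cR\leq(\log E)^{-62}
\end{equation}
implies delocalisation, quantum ergodicity and quantum diffusion. The graph is
deterministic, and the only average is over the spectrum. For lattices of
dimension $d\geq2$ with $W$ vertices per site, \eqref{criterion} holds when
$W\geq(\log L)^{63}$. Thus a power of $L$ is replaced by a power of $\log L$,
and in two dimensions states are extended up to the length $\exp(W^{1/63})$.
This is strong enough to reach infinite volume, where we obtain absolutely
continuous spectrum on lattices whose degree grows polylogarithmically.

We start with all edges open and close them one at a time, in random order,
using the composition rule for S-matrices \cite{KoS}. On average each step is
the classical elimination of a state from a Markov chain. The quantum
correction is a martingale increment, and unitarity bounds it in terms of the
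classical Dirichlet form. The treatment of a random elimination order by matrix
martingales is borrowed from Kyng and Sachdeva \cite{KyS}, who used it to solve
Laplacian linear systems. Following a resolvent along a stochastic flow is
familiar from random matrix theory \cite{SW}.

Section~\ref{prelim} introduces the models and relates their classical dynamics
to resistances. Section~\ref{smatrix} describes the effect of closing one edge.
The central estimates, Theorems~\ref{main} and~\ref{diffusion}, are proved in
section~\ref{resolvent}. From them we deduce delocalisation on compact graphs
(Theorem~\ref{compact}) and on infinite graphs (Theorem~\ref{infinite}) in
section~\ref{deloc}. Section~\ref{concl} discusses the results and their
limits. The letter $C$ denotes absolute constants, and no exponent of a
logarithm has been optimised.

\section{Preliminaries}\label{prelim}

\subsection{Quantum graphs}

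Let $\Gamma$ be a connected, locally finite graph without loops or multiple
edges. Each edge $e$ carries two directed bonds $b,\bar b$. The bond $b$ runs
from $o(b)$ to $t(b)$, and $d_x$ is the degree of the vertex $x$.

We use local non-Robin vertex conditions in the sense of \cite{BE}. They are
given by self adjoint, unitary vertex S-matrices $\sigma^x$ that do not depend
on the wave number. We label their entries by the bonds leaving $x$. The bond
S-matrix $\Sigma$ has entries $\Sigma_{bc}=\sigma^x_{b\bar c}$ if
$t(c)=o(b)=x$, and zero otherwise.

\begin{defn}\label{mixing}
The vertex conditions are \emph{mixing} if, for every $x$, one has
$|\sigma^x_{bc}|^2\leq4/d_x$ for all $b,c$, and the matrix
$(|\sigma^x_{bc}|^2-1/d_x)_{b,c}$ has operator norm at most $1/200$.
\end{defn}

An example for every large degree $d$ is the real symmetric Hartley matrix
$d^{-1/2}(\cos+\sin)(2\pi jk/d)$, $1\leq j,k\leq d$. For it the norm in
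question is at most $\sqrt{2/d}$.

If $\Gamma$ is compact, it has $E$ edges with lengths $1\leq l_e\leq2$ and
total length $\cL$. Let $\vl$ be the diagonal matrix of bond lengths. The
function given on each edge by
\[
 \psi_e(s)=a_b\,\ue^{\ui k(s-l_e/2)}+a_{\bar b}\,\ue^{-\ui k(s-l_e/2)}
\]
is a Laplace eigenfunction with eigenvalue $k^2>0$, iff
\[
 U(k)a=a\ ,\qquad U(k):=\ue^{\ui k\vl/2}\,\Sigma\,\ue^{\ui k\vl/2}\ ,
\]
see \cite{KS,BE}. For non-Robin conditions $\|\psi'\|^2=k^2\|\psi\|^2$, and
adding the two sides of this identity gives $\|\psi\|^2=\langle a,\vl a\rangle$.
The number of wave numbers $0<k_n\leq K$ is asymptotic to $\cL K/\pi$.

If the lengths are rationally independent, the phases $z_e=\ue^{\ui kl_e}$
equidistribute on the torus as $k$ runs through the half-line. Spectral
averages are therefore expectations $\EE$ over independent uniform phases, one
for each edge \cite{BaG}.

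\subsection{Classical dynamics and resistance}

For a finite set $I$ of edges let $\cH_I=\bigoplus_{i\in I}\mathbb C^2$ be the
space of bond amplitudes. A matrix $B$ on $\cH_I$ consists of $2\times2$ blocks
$B_{ij}$, with Hilbert--Schmidt norms $|B_{ij}|$. We write $\|B\|$ for its
operator norm, $\|B\|_2$ for its Hilbert--Schmidt norm, and $\diag B$ for its
block diagonal part.

Let $\cA_I$ be the real Hilbert space of self adjoint block diagonal matrices,
with $\langle f,g\rangle=\tr fg$ and $\|f\|_1=\sum_i|f_i|$. For $O\subset I$ we
regard $\cA_O$ as a subspace of $\cA_I$. A contraction $M$ on $\cH_I$ defines
the operators
\[
 \cP_Mf=\diag(MfM^*)\ ,\qquad\cK_M=1-\cP_M\ ,\qquad
 \cE_M=\tfrac12(\cK_M+\cK_M^*)
\]
on $\cA_I$. The map $\cP_M$ is the classical dynamics, its adjoint is
$\cP_{M^*}$, and $\cE_M(f)=\langle f,\cE_Mf\rangle$ is the Dirichlet form.
Expanding the square shows that
\begin{equation}\label{energy}
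 \|MfM^*-f\|_2^2\leq2\cE_M(f)\ .
\end{equation}
When $\cE_M$ is positive definite we put $\cG_M=\cE_M^{-1}$, so that
$\langle v,\cG_Mv\rangle=\sup_f\langle v,f\rangle^2/\cE_M(f)$.

\begin{defn}
A contraction $M$ is \emph{$\rho$-regular on} $A\subset I$ if $\cE_M$ is
positive definite, $|M_{ij}|^2\leq\rho$ for $i,j\in A$, and
\[
 \langle v,\cG_Mv\rangle\leq1.02\,\|v\|_2^2+\rho\,\|v\|_1^2
 \qquad\text{for }v\in\cA_A\ .
\]
\end{defn}

For a real function $\phi$ on the vertices let $\cD(\phi)$ be the sum of
$(\phi(x)-\phi(y))^2$ over all edges $\{x,y\}$. On a compact graph, $\cR$ is
the least constant such that $(\phi(x)-\phi(y))^2\leq\cR\,\cD(\phi)$ for all
$x,y,\phi$. On an infinite graph, the resistance $\cR(x)$ from $x$ to infinity
is the least constant such that $\phi(x)^2\leq\cR(x)\cD(\phi)$ for all finitely
supported $\phi$. Both quantities are at least $1/d_x$.

\begin{lemma}\label{resist}
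Let the vertex conditions be mixing and all degrees be at least $800$.
\begin{enumerate}
\item Let $\Gamma$ be compact, $0<\eta\leq10^{-3}$, $R=\ue^{-\eta\vl}$ and
$M=R^{1/2}\Sigma R^{1/2}$. Then
\begin{equation}\label{green}
 \langle v,\cG_Mv\rangle\leq1.01\,\|v\|_2^2+5\cR\,\|v\|_1^2
 +\frac{(\tr R^{-1}v)^2}{4\eta E}\ ,
\end{equation}
and $M$ is $\rho$-regular on all edges with $\rho=16\cR+1/(\eta E)$.
\item Let $\Gamma$ be infinite, $0.999\leq r<1$, and let $M$ be the compression
of $r\Sigma$ to $\cH_I$. Suppose that $\cR(x)\leq\varrho$ at the ends of all
edges in $A\subset I$. Then $|M_{ij}|^2\leq16\varrho$ for $i,j\in A$, and
$\langle v,\cG_Mv\rangle\leq1.01\|v\|_2^2+5\varrho\|v\|_1^2$ for $v\in\cA_A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bounds on the blocks follow from $|\sigma^x_{bc}|^2\leq4/d_x$.

Let $f$ be finitely supported. Write $f=f^{\rm d}+f^{\rm o}$, where $f^{\rm d}$
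has the entries $f_b:=f_{bb}$ and $f^{\rm o}$ the entries $f_{b\bar b}$. As
there are no loops, $\tr(f\Sigma f\Sigma^*)$ contains no cross terms between
the two parts. As there are no multiple edges, $\Sigma_{bc}$ and
$\Sigma_{\bar b\bar c}$ can both be non-zero only for $c=\bar b$. Hence
$\cE_\Sigma(f^{\rm o})\geq\frac{199}{200}\|f^{\rm o}\|_2^2$.

Let $u(x)$ and $w(x)$ be the means of $f_b$ over the bonds entering and leaving
$x$, and set $\phi=(u+w)/2$. Then
\[
 \mathcal Q:=\frac12\sum_b\Bigl[\bigl(f_b-\phi(o(b))\bigr)^2
 +\bigl(f_b-\phi(t(b))\bigr)^2\Bigr]
 =\|f^{\rm d}\|_2^2-\sum_xd_x\phi(x)^2\ .
\]
The matrices $(|\sigma^x_{bc}|^2-1/d_x)$ annihilate constants on both sides, so
\[
 \tr(f^{\rm d}\Sigma f^{\rm d}\Sigma^*)\leq\sum_xd_xu(x)w(x)+\mathcal Q/200\ .
\]
Since $uw\leq\phi^2$, we get
$\cE_\Sigma(f^{\rm d})\geq\frac{199}{200}\mathcal Q$.

Let $f^\phi$ be the scalar $\frac12(\phi(x)+\phi(y))$ on the edge $\{x,y\}$.
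The parallelogram law gives
$\mathcal Q=\|f^{\rm d}-f^\phi\|_2^2+\frac12\cD(\phi)$. Altogether,
\begin{equation}\label{split}
 \cE_\Sigma(f)\geq\tfrac{199}{200}
 \bigl(\|f-f^\phi\|_2^2+\tfrac12\cD(\phi)\bigr)\ .
\end{equation}

In the second case $\cE_M(f)\geq r^2\cE_\Sigma(f)$ and, for $v\in\cA_A$,
\[
 |\langle v,f\rangle|\leq\|v\|_2\|f-f^\phi\|_2
 +\sqrt{2\varrho\cD(\phi)}\,\|v\|_1\ .
\]
The claim follows from \eqref{split} and the Cauchy--Schwarz inequality.

In the first case, the degree-weighted mean of $\phi$ is $\tr f/2E$, and $\phi$
differs from it by at most $\sqrt{\cR\cD(\phi)}$. Thus
\[
 |\langle v,f\rangle|\leq\|v\|_2\|f-f^\phi\|_2+\sqrt{2\cR\cD(\phi)}\,\|v\|_1
 +|\tr v|\,\|f\|_2/\sqrt{2E}\ .
\]
We apply this and \eqref{split} to the pair $R^{-1}v$, $Rf$. Since
$\cE_M(f)\geq\cE_\Sigma(Rf)+2\eta\|Rf\|_2^2$, the Cauchy--Schwarz inequality
yields \eqref{green}.
\end{proof}

\section{The reduced S-matrix}\label{smatrix}

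Let $M$ be a contraction on $\cH_I$. We call the edges in a set $O\subset I$
\emph{open} and put $z_e=0$ for them. The other edges are \emph{closed} and
carry phases $|z_e|=1$. Let $Z=\bigoplus_ez_e$, and let $\Pi$ be the projection
onto $\cH_O$. If $1-ZM$ is invertible we define
\[
 G=M(1-ZM)^{-1}\ ,\qquad M_O=\Pi G\Pi\ .
\]
The matrix $M_O$, acting on $\cH_O$, is the S-matrix seen from the open edges.
Replacing $M,Z$ by their adjoints replaces $G$ by $G^*$. Every statement about
rows therefore has a counterpart for columns.

\begin{lemma}\label{ward}
The matrix $M_O$ is a contraction, and $\sum_{j\in O}|G_{ij}|^2\leq3$ whenever
$|G_{ii}|\leq1/3$. If $\|M\|\leq\ue^{-\eta}$, then $D=\Pi GG^*\Pi$ satisfies
$2\eta D\leq1-M_OM_O^*$.
\end{lemma}
\begin{proof}
From $G=(1+GZ)M$ and $ZZ^*=1-\Pi$ we obtain
\[
 GG^*\leq\|M\|^2\bigl(1+GZ+Z^*G^*+G(1-\Pi)G^*\bigr)\ .
\]
In particular $G\Pi G^*\leq1+GZ+Z^*G^*$. Compressing this to $\cH_O$, where $Z$
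vanishes, and taking the trace of its $i$-th diagonal block gives the first two
claims. Compressing the displayed inequality gives
$\ue^{2\eta}D\leq1+D-M_OM_O^*$.
\end{proof}

Now close one more edge $e\in O$, with $\|G_{ee}\|<1$, by a phase $z$. We mark
the resulting quantities with a prime. Let $\Pi_e$ project onto the block $e$,
and regard
\[
 \zeta=z(1-zG_{ee})^{-1}=\sum_{n\geq1}z^nG_{ee}^{n-1}
\]
as a matrix supported on that block. Its mean over $z$ vanishes. The resolvent
identity shows that $1-Z'M$ is invertible and that
\begin{equation}\label{update}
 G'=(1+G\zeta)G\ ,\qquad G'\Pi_e=\bar z\,G\zeta\ .
\end{equation}
Thus the new reduced matrix depends only on the old one and on $z$.

In the rest of this section $M$ denotes a contraction on $\cH_O$, and
$M'=\pi(M+M\zeta M)\pi$ with $\pi=1-\Pi_e$. We omit the subscripts $M$ and
$M'$, and write $\EE_z$ for the mean over $z$.

\begin{lemma}\label{covariance}
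Let $f\in\cA_O$ and $f'=\pi f\pi$, and put $Q=MfM^*-f$ and $Q'=M'f'M'^*-f'$.
Then
\begin{equation}\label{Qlaw}
 Q'=\pi(1+M\zeta)\,Q\,(1+M\zeta)^*\pi\ .
\end{equation}
Moreover, $\EE_z\cE'(f')\geq\min_{f_e}\cE(f'+f_e)$.
\end{lemma}
\begin{proof}
Put $T=1+M\zeta$ and $V=\pi M\zeta f_e\zeta^*M^*\pi$. By \eqref{update},
$\pi TMfM^*T^*\pi=M'f'M'^*+V$. Also $\pi TfT^*\pi=f'+V$. Subtracting gives
\eqref{Qlaw}.

Since $\|M_{ee}\|<1$, we can choose $f_e$ such that $Q_{ee}=0$. Then
\eqref{Qlaw} shows that $\EE_zQ'_{ii}=Q_{ii}$ for $i\neq e$. For this choice,
$\EE_z\cE'(f')=-\tr fQ=\cE(f)$.
\end{proof}

The next lemma measures the fluctuation of the Dirichlet form relative to the
form itself. This is the reason why no spectral gap will be needed.

\begin{lemma}\label{noise}
Let $J\subset A\subset O$, and suppose that $M_{ie}$ and $M_{ei}$ vanish for
$e\in J$, $i\notin A$. Let $\lambda$ be smaller than a suitable absolute
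constant. Assume that $\cE$ is positive definite, that $|M_{ij}|^2\leq\lambda$
for $i,j\in A$, and that
$\langle v,\cG v\rangle\leq2\|v\|_2^2+2\lambda\|v\|_1^2$ on $\cA_A$.

Then for $e\in J$ there are symmetric operators $Y=Y(e,z)$ on $\cA_O$ with
\begin{equation}\label{Ybound}
 \EE_zY=0\ ,\qquad
 \sum_{e\in J}\sup_z\|Yx\|_2^2\leq C\lambda\|x\|_2^2\quad(x\in\cA_O)\ ,
\end{equation}
such that $\cE'$ is positive definite and, as forms on $\cA_{O\setminus e}$,
\begin{equation}\label{Gstep}
 \cG'\leq\cG^{1/2}(1+Y+2Y^2)\,\cG^{1/2}\leq2\cG\ .
\end{equation}
\end{lemma}
\begin{proof}
Since $\sum_i|M_{ie}|^2\leq2$, the assumptions give, for $e\in J$,
\begin{equation}\label{local}
 |v_i|\leq|M_{ie}|\,y_i\ \text{ for all }i\quad\Longrightarrow\quad
 \langle v,\cG v\rangle\leq C\lambda\sum_iy_i^2\ .
\end{equation}
Let $X=\EE_z\cE'-\cE'$, extended by zero to the block $e$, and set
$Y=\cG^{1/2}X\cG^{1/2}$. Given $x$, put $f=\cG^{1/2}x$, so that
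$\cE(f)=\|x\|_2^2$. By \eqref{Qlaw}, the vector $v=(\cK'-\EE_z\cK')f'$
satisfies
\[
 |v_i|\leq C|M_{ie}|\bigl(|Q_{ei}|+|M_{ie}|\,|Q_{ee}|\bigr)\ .
\]
Hence \eqref{local} gives
$\langle v,\cG v\rangle\leq C\lambda\sum_i|Q_{ei}|^2$, uniformly in $z$. By
\eqref{energy} the sum of this over $e$ is at most $C\lambda\cE(f)$. The same
argument applies to $\cK'^*$, with $M^*$ in place of $M$. This proves
\eqref{Ybound}, and in particular $\|Y\|\leq1/4$.

Let $\cG^\circ$ be the compression of $\cG$ to $\cA_{O\setminus e}$. The
minimum in Lemma~\ref{covariance} is the quadratic form of $(\cG^\circ)^{-1}$,
so that $\cE'\geq(\cG^\circ)^{-1}-X$. The right-hand side is positive definite
because $\|Y\|<1$. Its inverse is the compression of
$\cG^{1/2}(1-Y)^{-1}\cG^{1/2}$, as one sees by expanding both in powers of $X$.
Finally, $(1-Y)^{-1}\leq1+Y+2Y^2\leq2$.
\end{proof}

\section{The resolvent}\label{resolvent}

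\subsection{The main estimate}

We use the matrix Freedman inequality \cite[Theorem~1.2]{Tr}. It concerns a
self adjoint matrix martingale of dimension $p$, started at zero, with
increments of norm at most $b$ and predictable quadratic variation of norm at
most $\sigma^2$. The probability that its norm ever reaches $s$ is at most
$2p\exp\bigl(-\frac{s^2/2}{\sigma^2+bs/3}\bigr)$. We need the following special
case, in which $\EE_t$ is the conditional expectation before step $t$.

\begin{lemma}\label{freedman}
Let $n\leq N$ and $q\geq\max\{6,\log N\}$. Let $\xi_0,\dots,\xi_{n-1}$ be an
adapted sequence of self adjoint matrices of dimension at most $4N$, with
$\|\xi_t\|\leq a$ and $\EE_t\xi_t^2\leq a^2/(n-t)$. Outside an event of
probability $8N\ue^{-q^2/2}$, all partial sums of $\xi_t-\EE_t\xi_t$ have norm
at most $aq^2$.
\end{lemma}
\begin{proof}
Take $b=2a$, $\sigma^2=2a^2q$ and $s=aq^2$.
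\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $q_0$ with the following property. Let $|I|=N$,
$q\geq\max\{q_0,\log N\}$ and $\rho\leq q^{-30}$. Let $J\subset A\subset I$,
and let $M$ be a contraction on $\cH_I$ that is $\rho$-regular on $A$, with
$M_{ie}=M_{ei}=0$ for $e\in J$, $i\notin A$. Close the edges of $J$ by
independent uniform phases, and leave $O=I\setminus J$ open.

Then, with probability at least $1-\ue^{-20q}$, the matrix $G$ exists, the form
$\cE_{M_O}$ is positive definite, and
\[
 |G_{ij}|^2\leq\rho q^7\quad(i,j\in A)\ ,\qquad
 \cG_{M_O}\leq(1+q^{-9})\,\cG_M\quad\text{on }\cA_O\ .
\]
The blocks $G_{ij}$ with $i\notin A$ or $j\notin A$ equal those of $M$.
\end{theorem}
\begin{proof}
The last claim follows from $G=M+MZG=M+GZM$. It also holds when only a part of
$J$ has been closed.

We close the edges of $J$ in a uniformly random order, independent of the
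phases. After $t$ steps, let $J_t$ be the set of the $m=|J|-t$ edges still to
be closed. Let $O_t=O\cup J_t$, let $M_t$ be the reduced matrix on $O_t$, and
write $\cG_t=\cG_{M_t}$. The current matrix $G$ is always kept on the whole of
$\cH_I$. Put $\lambda=\rho q^7\leq q^{-23}$.

We shall construct symmetric operators $\cS_t$ on $\cA_I$, with $\cS_0=0$ and
\begin{equation}\label{invariant}
 \cG_t\leq\cG_0^{1/2}(1+\cS_t)\,\cG_0^{1/2}\qquad\text{on }\cA_{O_t}\ .
\end{equation}
We monitor three conditions:
\begin{itemize}
\item[(a)] $\|\cS_t\|\leq q^{-9}$.
\item[(b)] $\sum_{j\in J_t}|G_{ij}|^4\leq\rho q^2$ and
$\sum_{j\in J_t}|G_{ji}|^4\leq\rho q^2$ for all $i\in A$.
\item[(c)] $|G_{ij}|^2\leq\lambda$ for all $i,j\in A$.
\end{itemize}
They hold at $t=0$. Let $\tau$ be the first time at which one of them fails.

For $t<\tau$ the next step is well defined and $\|\zeta\|^2\leq1.1$. Moreover,
Lemma~\ref{noise} applies to $M_t$, with the sets $J_t\subset A\cap O_t$. We
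apply Lemma~\ref{freedman} to increments that are set to zero for $t\geq\tau$.
We show that, outside the resulting exceptional events, (a)--(c) hold up to and
including time $\tau$. Then they never fail.

\emph{Condition (a).} By \eqref{invariant} and (a) there is an operator
$\cB:\cA_I\to\cA_{O_t}$, determined by the past, such that $\|\cB\|^2\leq2$ and
$\cG_t^{1/2}v=\cB\cG_0^{1/2}v$ for $v\in\cA_{O_t}$. With $Y$ from
Lemma~\ref{noise} we define
\[
 \cS_{t+1}=\cS_t+\xi_t\ ,\qquad\xi_t=\cB^*(Y+2Y^2)\cB\ .
\]
By \eqref{Gstep}, the inequality \eqref{invariant} persists.

The edge $e$ is uniform in $J_t$, so \eqref{Ybound} gives
$\EE_tY^2\leq C\lambda/m$. Hence $\|\xi_t\|\leq C\sqrt\lambda$, and both
$\EE_t\xi_t$ and $\EE_t\xi_t^2$ have norm at most $C\lambda/m$.
Lemma~\ref{freedman} yields
\[
 \|\cS_t\|\leq C\sqrt\lambda\,q^2+C\lambda q\leq q^{-9}\ .
\]

\emph{Condition (b).} Fix $i\in A$. For $e,j\in J_t$ put $\mu_j=|G_{ij}|^2$ and
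$p_{ej}=|G_{ej}|^2$, and let $\Lambda=\sum_{j\in J_t}\mu_j^2$. By (c) and
Lemma~\ref{ward},
\[
 \mu_j,\ p_{ej}\leq\lambda\ ,\qquad\sum_j\mu_j\leq3\ ,\qquad
 \sum_jp_{ej}\leq2\ .
\]
Closing $e$ adds $\beta_j=G_{ie}\zeta G_{ej}$ to $G_{ij}$, where
$|\beta_j|^2\leq1.1\,\mu_ep_{ej}$. Expanding the fourth power, we find
\begin{equation}\label{Lstep}
 \Lambda'-\Lambda=-\mu_e^2+4\re\tr(G_{ie}\zeta\chi_e)+s_e\ ,\qquad
 \chi_e=\sum_{j\in J_t\setminus e}G_{ej}\,\mu_j\,G_{ij}^*\ ,
\end{equation}
with
\[
 0\leq s_e\leq\sum_j\bigl(10\mu_j|\beta_j|^2+2|\beta_j|^4\bigr)
 \leq11\mu_e\sum_jp_{ej}\mu_j+5\lambda\mu_e^2\ .
\]

Let $\hat\mu\in\cA_{J_t}$ have the scalar blocks $\mu_j$. Then
$\|\hat\mu\|_2^2=2\Lambda$ and $\|\hat\mu\|_1^2\leq18$. Regularity,
\eqref{invariant} and (a) give
$\langle\hat\mu,\cG_t\hat\mu\rangle\leq\frac{30}{29}(2\Lambda+18\rho)$. Since
$\|\hat\mu\|_2^4\leq\cE_{M_t}(\hat\mu)\langle\hat\mu,\cG_t\hat\mu\rangle$, it
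follows that $\cE_{M_t}(\hat\mu)\geq\frac{29}{30}(2\Lambda-18\rho)$. Therefore
\[
 \sum_{e,j\in J_t}\mu_ep_{ej}\mu_j=2\Lambda-\cE_{M_t}(\hat\mu)
 \leq\frac{\Lambda}{15}+18\rho\ .
\]
The middle term in \eqref{Lstep} has mean zero, and so
\[
 \EE_t(\Lambda'-\Lambda)\leq\frac1m\Bigl(-\Lambda+\frac{11}{15}\Lambda
 +5\lambda\Lambda+198\rho\Bigr)\leq\frac{198\rho}{m}\ .
\]

For the fluctuations, let $y$ be the block column
$(\mu_jG_{ij}^*)_{j\in J_t}$. Then $\chi_e=(M_ty)_e-G_{ee}y_e$. As $M_t$ is a
contraction,
\[
 \sum_e|\chi_e|^2\leq4\sum_j\mu_j^3\leq12\lambda^2\ .
\]
We also have $\mu_e^2+s_e\leq C\lambda\mu_e$. Together these bounds give
$\sum_e\sup_z|\Lambda'-\Lambda|^2\leq C\lambda^3$. Initially
$\Lambda\leq2\rho$, so Lemma~\ref{freedman} yields
\[
 \Lambda\leq2\rho+400\rho q+C\lambda^{3/2}q^2\leq\rho q^2\ .
\]
Columns are treated in the same way.

\emph{Condition (c).} The increment $G_{ie}\zeta G_{ej}$ of $G_{ij}$ has mean
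zero. By (b) and the Cauchy--Schwarz inequality,
\[
 \sum_{e\in J_t}\sup_z|G_{ie}\zeta G_{ej}|^2\leq1.1\,\rho q^2\ .
\]
We apply Lemma~\ref{freedman} to the real and imaginary parts of the four
entries. This gives $|G_{ij}|\leq\sqrt\rho+C\sqrt\rho\,q^3\leq\sqrt\lambda$.

The exceptional events have total probability at most
$CN^3\ue^{-q^2/2}\leq\ue^{-20q}$.
\end{proof}

\subsection{Quantum diffusion}

Suppose now that all edges are closed and that $\|M\|<1$. The terms of the
Neumann series for $G$ are homogeneous of different degrees in the phases. For
$f,g\in\cA_I$ we therefore have
\[
 \EE\tr(gGfG^*)=\sum_{n\geq1}\EE\tr\bigl(g(ZM)^nf(ZM)^{*n}\bigr)\ .
\]
This is the quantum correlation function of $f$ and $g$, summed over time. The
next theorem compares it with its classical counterpart.

\begin{theorem}\label{diffusion}
In Theorem~\ref{main} let $J=A=I$, and assume that $\|M\|\leq\ue^{-\eta}$ with
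$1/N\leq\eta\leq1$. Then for $f,g\in\cA_I$ with $\|f\|,\|g\|\leq1$,
\[
 \Bigl|\EE\tr(gGfG^*)-\sum_{n\geq1}\langle g,\cP_M^nf\rangle\Bigr|
 \leq\frac{\rho q^9N+1}{\eta}\ .
\]
\end{theorem}
\begin{proof}
We use the process of the preceding proof. At time $t$ write $\cK=\cK_{M_t}$,
and let $\diag_t$ be the block diagonal part on $O_t$. By Lemma~\ref{ward},
$\|M_t\|<1$, so $\cK^{-1}=\sum_{n\geq0}\cP_{M_t}^n$ exists and preserves the
order of matrices. Define
\[
 h=\cK^{-1}\diag_t(GfG^*)\ ,\qquad H=G(f+h)G^*\ ,\qquad\Phi_t=\tr gH\ .
\]
Then $\diag_tH=h$. The initial value $\Phi_0$ is the classical sum in the
theorem, and the final value $\Phi_N$ is $\tr(gGfG^*)$. Let $\tilde h$ be
defined like $h$, with $G^*,\cK^*,g$ in place of $G,\cK,f$.

Close the edge $e$, and let $h^\circ$ be $h$ with its block $e$ removed. Using
\eqref{update} and $H_{ee}=h_e$, we obtain
\[
 G'(f+h^\circ)G'^*=H+\Xi+\Xi^*\ ,\qquad\Xi=G\zeta H\ .
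\]
Consequently $h'=h^\circ+\cK'^{-1}v$, where $v=\diag_{t+1}(\Xi+\Xi^*)$. In the
same way $\tilde h'=\tilde h^\circ+(\cK'^*)^{-1}\tilde v$. Since
$\diag_{t+1}(G'^*gG')=\cK'^*\tilde h'$, it follows that
\[
 \Phi_{t+1}-\Phi_t=\tr g(\Xi+\Xi^*)+\langle\tilde h^\circ,v\rangle
 +\langle\tilde v,\cK'^{-1}v\rangle\ .
\]
The first two terms have mean zero.

For $x=\cK'^{-1}v$ we have $\cE'(x)=\langle x,v\rangle$, and hence
$\cE'(x)\leq\langle v,\cG'v\rangle$. This gives
\begin{equation}\label{sector}
 \langle\tilde v,\cK'^{-1}v\rangle^2\leq
 \langle\tilde v,\cG'\tilde v\rangle\,\langle v,\cG'v\rangle\ .
\end{equation}

Let $t<\tau$, and put $B=\Pi GfG^*\Pi$. We have $|v_i|\leq C|G_{ie}||H_{ei}|$
for $i\in O_{t+1}$. The bounds \eqref{local}, \eqref{Gstep} and \eqref{energy}
then imply
\[
 \sum_{e\in O_t}\sup_z\langle v,\cG'v\rangle
 \leq C\lambda\|\Pi H\Pi-h\|_2^2
 \leq C\lambda\bigl(\|B\|_2^2+\cE_{M_t}(h)\bigr)\ .
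\]

With $D$ from Lemma~\ref{ward} we have $-D\leq B\leq D$. That lemma gives
$\|D\|\leq1/2\eta$ and, in its version for columns, $\tr D\leq3N$. Hence
$\|B\|_2^2\leq3N/2\eta$. It also gives $2\eta\diag D\leq\cK1$, so that
$\|h\|\leq1/2\eta$. Therefore $\cE_{M_t}(h)=\tr hB\leq3N/2\eta$.

The same estimates hold for $\tilde v$. By \eqref{sector} we conclude that
\[
 |\EE_t(\Phi_{t+1}-\Phi_t)|\leq\frac{C\lambda N}{\eta m}\ ,\qquad
 |\EE\Phi_{\min\{\tau,N\}}-\Phi_0|\leq\frac{C\lambda qN}{\eta}\ .
\]
At all times $\|G\|\leq2/\eta$ and $\|h\|\leq1/2\eta$, so that
$|\Phi_t|\leq CN\eta^{-3}$. The event $\tau\leq N$ has probability at most
$\ue^{-20q}$, and therefore contributes at most $1/\eta$.
\end{proof}

For a compact graph and $M$ as in Lemma~\ref{resist}, the natural size of both
sides is $E/\eta$. Under the condition \eqref{criterion}, the error is smaller
than this by a factor $C(\cR+1/\eta E)\log^9E$. The theorem applies for times
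$1/\eta$ up to $E/\log^{31}E$, while the Heisenberg time is of order $E$.

\section{Delocalisation}\label{deloc}

\subsection{Compact graphs}

Let $\psi_n$, $n\geq1$, be orthonormal Laplace eigenfunctions with wave numbers
$0<k_1\leq k_2\leq\dots$.

\begin{theorem}\label{compact}
Let $\Gamma$ be a compact graph with mixing vertex conditions and rationally
independent edge lengths in $[1,2]$. Suppose that $E$ exceeds an absolute
constant and that $\cR\leq(\log E)^{-62}$.
\begin{enumerate}
\item For all $n$ outside a set of upper density at most $E^{-10}$,
\[
 \|\psi_n\|_\infty^2\leq\frac{8\log^{31}E}{E}\ .
\]
\item Let $f:\Gamma\to[-1,1]$ be constant on each edge, with mean value
$\bar f$ over $\Gamma$. Then
\[
 \limsup_{n\to\infty}\frac1n\sum_{j=1}^n
 \bigl|\langle\psi_j,f\psi_j\rangle-\bar f\bigr|^2\leq C\,\cR^{1/2}\log^9E\ .
\]
\item Let $E^{-1}\log^{31}E\leq\eta\leq10^{-3}$. The smoothed level count
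\[
 n_\eta(k)=\sum_n\frac{\eta^2}{(k-k_n)^2+\eta^2}
\]
has spectral mean $\eta\cL$ and variance at most
$C\bigl(\cR+\frac1{\eta E}\bigr)(\log E)^7\,\eta\cL$.
\end{enumerate}
\end{theorem}

The first bound is optimal up to the logarithm. For Poissonian levels the
variance in the third statement would be $\eta\cL/2$.

\begin{proof}
Put $q=\log E$. All degrees are at least $1/\cR$, so Lemma~\ref{resist}
applies, and $\cR\geq1/E$.

The meromorphic function $F=(1+U)(1-U)^{-1}$ has non-negative real part in the
upper half plane and is bounded towards $\ui\infty$. On the real axis its real
part vanishes away from the poles. At a pole $k_n$, the compression of
$\mathrm dU/\mathrm dk$ to $\ker(1-U(k_n))$ is that of $\ui\vl$. The residue is
therefore $2\ui\sum aa^*$, summed over a basis of this kernel that is
orthonormal for $\langle a,\vl a\rangle$. The Herglotz representation now reads
\begin{equation}\label{herglotz}
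 \re F(k+\ui\eta)=\sum_n\frac{2\eta}{(k-k_n)^2+\eta^2}\,a_na_n^*\ .
\end{equation}
Here $a_n$ is the amplitude vector of $\psi_n$. The sum also includes the poles
$k_n\leq0$, whose contribution vanishes as $k\to\infty$.

On the other hand, with $M$ from Lemma~\ref{resist} and $Z=\ue^{\ui k\vl}$,
\begin{equation}\label{FG}
 F(k+\ui\eta)=1+2Z^{1/2}GZ^{1/2}\ .
\end{equation}

1. Choose $\eta=q^{31}/E$, so that $\rho=16\cR+1/\eta E\leq q^{-30}$. Call $k$
bad if $\|G_{ee}\|\geq1/2$ for some $e$. This is a closed condition on the
phases. By Theorem~\ref{main} and equidistribution, the bad $k$ have upper
density at most $E^{-20}$.

If $|k-k_n|\leq\eta$ for some $k$ that is not bad, \eqref{herglotz} and
\eqref{FG} give $|a_{n,b}|^2\leq2\eta$ for all bonds $b$. Hence
$\|\psi_n\|_\infty^2\leq8\eta$. So every exceptional $k_n$ is the centre of an
interval of length $2\eta$ consisting of bad points. The trace of
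\eqref{herglotz}, together with $\|G\|\leq2/\eta$, shows that any point lies in
at most $CE$ of these intervals. By Weyl's law, the exceptional indices have
upper density at most $CE^{-20}/\eta\leq E^{-10}$.

2. Choose $\eta=\cR^{-1/2}/E$. Then $\eta\leq\min\{\cR^{1/2},E^{-1/2}\}$ and
$\rho\leq2\cR^{1/2}\leq q^{-30}$. Let $g$ have the scalar blocks
$l_e(f_e-\bar f)$, so that $\tr g=0$ and $\|g\|\leq4$. As $n\to\infty$,
\[
 \langle\psi_n,f\psi_n\rangle-\bar f=\langle a_n,ga_n\rangle+o(1)\ .
\]

Insert \eqref{herglotz} into $\tr(g\re F\,g\re F)$. All terms of the resulting
double sum are non-negative. We keep the diagonal ones and average over $k$. By
Weyl's law, the upper limit in the statement is at most
$\frac{C\eta}{E}\,\EE\tr(g\re F\,g\re F)$.

Next insert \eqref{FG}. The terms that contain only $G$, or only $G^*$, have
mean zero, and so
\[
 \EE\tr(g\re F\,g\re F)=\tr g^2+2\,\EE\tr(gGgG^*)\ .
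\]
The classical counterpart of $\EE\tr(gGgG^*)$ is at most
$\langle g,\cK_M^{-1}g\rangle\leq\langle g,\cG_Mg\rangle$. Since
$|\tr R^{-1}g|\leq C\eta E$, the bound \eqref{green} shows that this is at most
$C(E+\cR E^2)$. Theorem~\ref{diffusion} now bounds the upper limit by
\[
 C\bigl(\eta+\eta E\cR+\rho q^9+1/E\bigr)\leq C\,\cR^{1/2}q^9\ .
\]

3. By \eqref{herglotz} and \eqref{FG},
$n_\eta=\eta\cL+\eta\re\tr(\vl ZG)+o(1)$. We use the periodic orbit expansion
\[
 -\log\det(1-ZM)=\sum_{\alpha\neq0}c_\alpha z^\alpha\ue^{-\eta L_\alpha}\ ,
 \qquad L_\alpha=\sum_e\alpha_el_e\leq2\sum_e\alpha_e^2\ ,
\]
whose coefficients $c_\alpha$ do not depend on $\eta$. Applying
$z_e\partial/\partial z_e$ to it gives $z_e\tr G_{ee}$. Hence $\tr(\vl ZG)$ has
mean zero. Using $L_\alpha\ue^{-\eta L_\alpha}\leq1/\eta$, we obtain
\[
 \EE|\tr(\vl ZG)|^2=\sum_\alpha L_\alpha^2|c_\alpha|^2\ue^{-2\eta L_\alpha}
 \leq\frac2\eta\sum_e\sum_\alpha\alpha_e^2|c_\alpha|^2\ue^{-\eta L_\alpha}\ .
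\]
The inner sum equals $\EE|\tr G_{ee}|^2$ at the damping $\eta/2$. By
Theorem~\ref{main}, and since $\|G\|\leq C/\eta$ on the exceptional event, it
is at most $C(\cR+1/\eta E)q^7$.
\end{proof}

\subsection{Infinite graphs}

On an infinite graph we consider the quantum evolution $Z\Sigma$ on square
summable bond amplitudes, with independent uniform phases $z_e$. This unitary
operator is the usual network model for a quantum graph with disordered lengths.

\begin{theorem}\label{infinite}
There is an absolute constant $q_0$ such that the following holds. Let $\Gamma$
be infinite, with mixing vertex conditions. Suppose that its edges can be
enumerated as $e_1,e_2,\dots$ in such a way that
\begin{equation}\label{decay}
 \cR(x)\leq(q_0+\log n)^{-62}
\end{equation}
whenever the vertex $x$ has distance at most one from an end of $e_n$. Then,
almost surely, the absolutely continuous spectrum of $Z\Sigma$ is the entire
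unit circle.
\end{theorem}
\begin{proof}
We close the graph shell by shell, from the outside inwards. Let
\[
 q_j=q_0^{2^j}\ ,\qquad I_0=\{e_1\}\ ,\qquad
 I_j=\{e_n;\ \log n\leq q_j\}\quad(j\geq1)\ .
\]
Put $J_j=I_j\setminus I_{j-1}$. Let $A_j$ consist of the edges of $I_j$ that
share a vertex with an edge outside $I_{j-1}$. Then $J_j\subset A_j$ and
$A_{j+1}\cap I_j\subset A_j$. By \eqref{decay}, the ends of the edges in $A_j$
have resistance at most $q_{j-1}^{-62}=q_j^{-31}$.

Fix $0.999\leq r<1$ and a large integer $p$, and let $M^{(p)}$ be the
compression of $r\Sigma$ to $I_p$. Obtain $M^{(j-1)}$ from $M^{(j)}$ by closing
$J_j$. We claim that Theorem~\ref{main} applies in step $j$, with $q=q_j$,
$\rho=q_j^{-30}$, $J=J_j$ and $A=A_j$, provided that its conclusions held in
the preceding steps.

Indeed, by induction $M^{(j)}$ differs from $r\Sigma$ only in blocks with both
indices in $A_{j+1}\cap I_j$. Their squared norms are at most
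$q_{j+1}^{-23}=q_j^{-46}$. In particular there is no coupling between $J_j$ and
$I_j\setminus A_j$. Moreover, on $\cA_{I_j}$,
\[
 \cG_{M^{(j)}}\leq\prod_{i>j}(1+q_i^{-9})\;\cG_{M^{(p)}}
 \leq1.005\,\cG_{M^{(p)}}\ .
\]
The second part of Lemma~\ref{resist} now shows that $M^{(j)}$ is
$\rho$-regular on $A_j$. This proves the claim.

With probability at least $1-\sum_{j\geq1}\ue^{-20q_j}\geq1/2$ we thus arrive
at $|M^{(0)}|^2\leq q_1^{-23}$. Closing $e_1$ as well gives
$\|G_{e_1e_1}\|\leq1/4$. Let $b$ be a bond of $e_1$. As $p\to\infty$ the
truncated resolvents converge, by their Neumann series. Hence, with probability
at least $1/2$,
\[
 \re\bigl[(1+rZ\Sigma)(1-rZ\Sigma)^{-1}\bigr]_{bb}\geq1/2\ .
\]

The law of $Z$ is invariant under multiplication by $\ue^{-\ui\theta}$, so the
same holds with $r\ue^{-\ui\theta}$ in place of $r$. The left-hand side is then
the Poisson integral of the spectral measure of $b$. As $r\to1$ it converges,
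for almost every $\theta$, to the density of the absolutely continuous part. By
Fatou's lemma, every arc therefore carries absolutely continuous spectrum with
positive probability.

Changing finitely many phases is a perturbation of finite rank. It leaves the
absolutely continuous part unchanged up to unitary equivalence \cite{BK}. By
Kolmogorov's zero-one law the probability is therefore one. Taking a countable
base of arcs completes the proof.
\end{proof}

\subsection{Lattices}

Replace each site $x$ of a $d$-dimensional lattice by $W(x)$ vertices, and join
two vertices whenever their sites are nearest neighbours. Impose any mixing
vertex conditions. In the following, constants may depend on $d$.

\begin{cor}\label{lattices}
\begin{enumerate}
\item Consider the torus $(\mathbb Z/L\mathbb Z)^d$, $L\geq3$, with a
sufficiently large constant $W$ and rationally independent lengths in $[1,2]$.
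The conclusions of Theorem~\ref{compact} hold if
\[
 L\leq W^2/\log^{63}W\quad(d=1)\ ,\qquad
 L\leq\exp\bigl(W^{1/63}\bigr)\quad(d\geq2)\ .
\]
\item Consider $\mathbb Z^d$, $d\geq2$, with
$W(x)=\lceil\log^{63}(|x|_1+K)\rceil$ and $K$ sufficiently large. Almost
surely, the absolutely continuous spectrum of $Z\Sigma$ is the entire circle.
\end{enumerate}
\end{cor}
\begin{proof}
The effective resistance is at most the energy of any unit flow
\cite[Chapter~2]{LP}. Starting from a vertex, we first distribute the current
evenly over the vertices of a neighbouring site. We then follow a unit flow on
the lattice, sharing it equally among the $W(x)W(y)$ edges between two sites.

On the torus we collect the current in the same way at the target vertex. This
gives $\cR\leq C(1/W+r_d/W^2)$, where $r_1=L$, $r_2=\log L$ and $r_d=1$ for
$d\geq3$ are the orders of the resistances of the torus itself. As
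$E=dW^2L^d$, condition \eqref{criterion} follows.

On $\mathbb Z^d$ we take the first step away from the origin, and continue in a
planar quadrant along which $|x|_1$ increases. There we use the flow of
P\'olya's urn, which passes a current $1/(n+1)$ through each of the $n+1$ sites
at level $n$. The resistance to infinity is thus at most
\[
 \frac1{W(x)}+\sum_{n\geq0}\frac{1}{(n+1)\log^{126}(|x|_1+n+K)}
 \leq\frac{C}{W(x)}\ .
\]
Enumerate the edges by their distance from the origin. The index $n$ of an edge
near $x$ then satisfies $\log n\leq C\log(|x|_1+K)$, and \eqref{decay} follows.
\end{proof}

\section{Conclusions}\label{concl}

We set out to determine which classical property makes the eigenfunctions of a
quantum graph extended. For mixing vertex conditions, a logarithmically small
electrical resistance suffices. It controls the size and distribution of
eigenfunctions, the transport of wave packets and the number variance, whatever
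the geometry of the graph. The lattices of Corollary~\ref{lattices} are far
from rapidly mixing, since their classical relaxation time is of order $L^2$.
In two dimensions this may be within a logarithmic factor of the Heisenberg time.

In one dimension the corollary reaches, up to logarithms, the expected
localisation length, which is the number $W^2$ of channels. In two dimensions
it gives a stretched exponential in place of the exponential predicted by
scaling theory.

Several questions are not answered here. For $d\geq3$ one expects extended
states on the infinite lattice at a fixed, large degree. We have not proved
this. Our logarithms serve to exclude rare resonant regions, which are
unavoidable at fixed degree in infinite volume. We have also not shown that the
spectrum in Theorem~\ref{infinite} is purely absolutely continuous, or that the
levels in Theorem~\ref{compact} follow random matrix statistics on the scale of
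their mean spacing. Finally, Kirchhoff conditions at vertices of large degree
reflect almost totally, and are therefore not covered by
Definition~\ref{mixing}.

\end{document}
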